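# Transcendence and irreducibility of Garnier systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Garnier systems of every rank $N$, with regular or irregular poles and arbitrary exponents. If the associated linear equation has Galois group $\mathrm{SL}_2(\mathbb C)$ and no removable pole, we prove that the solution has transcendence degree $0$ or $2N$ over every differential field of meromorphic functions containing the times. It is therefore either algebraic or irreducible in the sense of Painlevé and Umemura.

## 1. Introduction

A Garnier system of rank $N$ governs the isomonodromic deformations of a second order linear equation on $\mathbb P^1$ with $N+3$ poles, counted with multiplicity. It has $N$ times $t$ and $2N$ unknowns $y=(q,p)$. For $N=1$ these are the Painlevé equations. The basic problem is to decide which solutions satisfy further algebraic relations, and whether the others are new functions.

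### Previous results

* For $N=1$ the problem was solved, equation by equation, by Nishioka, Umemura, Murata, Noumi, Okamoto and Watanabe. See [U] and the account in [NP].
* For $N\ge2$ the algebraic solutions have been classified, by Diarra–Loray [DL] in the irregular case and by Lam–Landesman–Litt [LLL] and Bronstein–Maret [BM] in the Fuchsian case.
* Special solutions come from reducible monodromy, from a local monodromy $\pm1$ [Maz], and from dihedral monodromy [KK]. Mazzocco [Maz] conjectured that, outside the first two cases, Fuchsian solutions are algebraic or non-classical. Diarra and Loray state the expectation that general solutions are "very transcendental", in the irregular case too.
* On character varieties of punctured spheres, Zariski density of infinite mapping class group orbits is known for four punctures [CL], for Deroin–Tholozan representations [BFM], and under genericity hypotheses [GT, CoL]. These results concern the algebraic structure on the monodromy side, which the Riemann–Hilbert map does not preserve.

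To my knowledge, the transcendence problem was open for every $N\ge2$.

### Results

Call a solution

* *reducible* if the differential Galois group of its linear equation is reducible;
* *dihedral of genus $g$* if this group is irreducible and preserves a pair of lines, which are exchanged around exactly $2g+2$ poles;
* *smaller* if some regular pole has local monodromy $\pm1$;
* *nondegenerate* if it is none of these.

A *differential field* will be a field of meromorphic functions of $t$ that contains $\mathbb C(t)$ and is stable under all $\partial/\partial t_i$. Domains may always be shrunk.

**Theorem 1.** *Consider any Garnier system of rank $N\ge1$, with regular, unramified or ramified poles and arbitrary exponents. Let $y$ be a solution that is neither reducible nor smaller, and let $K$ be a differential field.*

*(a) If $y$ is nondegenerate, then $\operatorname{trdeg}K(y)/K\in\{0,2N\}$.*

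*(b) If $y$ is dihedral of genus $g$, then $\operatorname{trdeg}K(y)/K\in\{0,2g\}$.*

Combine this with [DL] and [BM]. For $N\ge4$, every non-smaller solution with Galois group $\mathrm{SL}_2(\mathbb C)$ has $2N$ algebraically independent components over $\mathbb C(t)$. For irregular systems with $N=2,3$, the only exceptions are the three solutions found in [DL], up to symmetries.

Theorem 1 follows from a geometric statement. Let $y(t,w)$ be a holomorphic family of distinct solutions, with $t$ in an open set $U$ and $w$ in a connected manifold $W$ of dimension $m$. Call it an *algebraic family* if the Zariski closure of $y(t,W)$ has dimension $m$ for each $t\in U$. The dependence on $t$ may be transcendental.

**Theorem 2.** *(a) An algebraic family containing a nondegenerate solution has dimension $0$ or $2N$.*

*(b) An algebraic family of non-smaller dihedral solutions of genus $g$ has dimension $0$ or $2g$.*

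Following Umemura, consider towers of differential fields $\mathbb C(t)=K_0\subset\dots\subset K_s$ in which each step is of one of two kinds:

1. $\operatorname{trdeg}K_i/K_{i-1}\le1$;
2. $K_i=K_{i-1}(z)$, where $z$ takes values in a complex algebraic group and its logarithmic derivatives $(\partial z)z^{-1}$ have coefficients in $K_{i-1}$.

This covers algebraic equations, first order equations, quadratures, linear equations and substitution into abelian functions. Elements of such towers are called *classical*.

**Corollary 3.** *A solution that is neither reducible nor smaller is algebraic or non-classical. For nondegenerate solutions this remains true if all steps of transcendence degree less than $2N$ are allowed.*

This proves Mazzocco's conjecture, and its irregular analogue, for this notion of classical function. Her paper defines the notion one variable at a time, and I do not treat that variant.

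**Corollary 4.** *Let $\rho$ be a Zariski dense $\mathrm{SL}_2(\mathbb C)$-representation of a punctured sphere group with no peripheral monodromy $\pm1$. Its pure mapping class group orbit is finite or Zariski dense in the relative character variety.*

### Method

An algebraic family stays algebraic, of bounded degree, for all times. We send the time to infinity.

In the Fuchsian case we iterate Dehn twists. They shear the family unless it is tangent to Goldman's flows (§3).

In the irregular case we follow Boutroux rays. Along them the Riemann–Hilbert map degenerates to the abelian one of a hyperelliptic curve (§6). There the statement is essentially the minimality of Manin kernels, due to Buium and Hrushovski–Sokolović (§4). The link between triangulations and WKB asymptotics is that of Gaiotto–Moore–Neitzke [GMN]. The main combinatorial step (§5) is a relative of a theorem of Allegretti–Bridgeland [AB], with an extra constraint that keeps the exponents fixed.

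## 2. Setting

### 2.1 The equations

Fix $\kappa_i\in\frac12\mathbb Z_{\ge0}$ and $\theta_i\in\mathbb C$, with $\theta_i=0$ if $\kappa_i\notin\mathbb Z$. Put $d_i=\lceil\kappa_i\rceil+1$ and $N=\sum d_i-3\ge1$.

A *time* $t$ consists of distinct points $a_i\in\mathbb C$ and polar parts $\varphi_i=\sum_j c_{ij}z^{-j}$. Here $z=x-a_i$, the index $j$ runs over the positive numbers among $\kappa_i,\kappa_i-1,\dots$, and the leading coefficient is nonzero. If $\kappa_i\notin\mathbb Z$, we take $\varphi_i$ up to sign. Times form a manifold $T$ of dimension $N+3$. Put $D(x)=\prod(x-a_i)^{d_i}$.

The phase space $P_t$ consists of the equations $u''=Qu$, with $Q$ rational and $O(x^{-4})$ at infinity, such that
$$Q=\varphi_i'^2+\frac{\theta_i\varphi_i'}{z}+\frac{\theta_i^2-1}{4z^2}+O(z^{-d_i})\quad\text{at }a_i, \tag{1}$$
and such that $Q$ has exactly $N$ other poles $q_j$, all apparent. This means that $Q=\frac34(x-q_j)^{-2}+\alpha_j(x-q_j)^{-1}+\alpha_j^2+O(x-q_j)$. If $Q_t$ is one function satisfying (1) with no other poles, then
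$$Q=Q_t+\frac{h(x)}{D(x)}+\sum_j\frac{D(q_j)}{D(x)}\Big(\frac{3}{4(x-q_j)^2}-\frac{p_j}{x-q_j}\Big),\qquad\deg h<N. \tag{2}$$
Apparentness determines $h$ as a rational function of $(q,p)$, of degree bounded independently of $t$. We embed $P_t$ in a fixed affine space by generators of the symmetric polynomials in the pairs $(q_j,p_j)$.

The Garnier system is the integrable system of rational equations for $(q,p)$ along whose solutions the monodromy and Stokes data are constant; see [DL]. Three of the $N+3$ flows are Möbius changes of $x$. The system with $N$ times is the restriction to a slice transverse to them. Möbius changes act algebraically, so an algebraic family over an open set of the slice gives one over an open set of $T$.

### 2.2 Stokes data

Let $S$ be the sphere punctured at the regular poles, with a small disc removed around each irregular pole. On the boundary circle at $a_i$, mark the $k_i=2\kappa_i$ directions in which the leading term of $\varphi_i$ is real. The marked points cut the circle into *segments*. The circle is *even* or *odd* according to the parity of $k_i$. Over the universal cover $\tilde T$ we identify all these surfaces.

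Multiplying solutions by $\prod(x-q_j)^{1/2}(x-a_1)^{-N/2}$ removes the monodromy $-1$ at the $q_j$ and gives an $\mathrm{SL}_2$-local system on $S$. Each marked point $v$ carries the line $\ell_v$ of solutions recessive in that direction. The lines at the two ends of a segment are distinct. The local system with these lines is the *Stokes datum*.

Choose nonzero $u_v\in\ell_v$. For a path $e$ from $v$ to $v'$, put $\lambda_e=\det(u_v,u_{v'})$, computed by transport along $e$. The exponents fix the trace at each puncture. For each even circle they also fix the alternating product of the $\lambda_e$ over its segments, which up to sign is an eigenvalue of the formal monodromy. All Stokes data below have these fixed values.

By Ramis's density theorem, the Galois group is reducible exactly when some rank one sub-local system contains every second line on each circle. It preserves a pair of lines exactly when the monodromy preserves a pair containing all the $\ell_v$. Nondegeneracy is a Zariski open condition on Stokes data.

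We use two standard facts.

**(R1)** *A non-smaller equation in $P_t$ is determined by its Stokes datum.*

Indeed, take corresponding bases $(u_1,u_2)$ and $(\tilde u_1,\tilde u_2)$ for two equations with the same datum. The local asymptotics show that $(u_1\tilde u_2-u_2\tilde u_1)^2$ is rational and vanishes to order at least $2d_i$ at $a_i$. It has at least $2N+6$ zeros and at most $2N+4$ poles, so it vanishes. Hence $u_1/u_2=\tilde u_1/\tilde u_2$, and the equations agree.

**(R2) Painlevé property.** *Let a connected manifold $W$ parametrize nondegenerate Stokes data holomorphically. The set $\Omega$ of $(t,w)\in\tilde T\times W$ such that $w$ is the datum of an equation $y(t,w)\in P_t$ is the complement of an analytic subset, and $y$ is holomorphic on $\Omega$.*

The Birkhoff–Sibuya–Malgrange theorem with parameters [Si, Mal, H] gives, locally on $\tilde T\times W$, a holomorphic family of connections with these data on bundles of degree $-1$. The set $\Omega$ is where the bundle is $\mathcal O\oplus\mathcal O(-1)$ and the $N$ apparent singularities of the cyclic vector $\mathcal O$ are distinct and avoid the $a_i$ and $\infty$.

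**Lemma 5.** *Let $W$ be as in (R2), of dimension $m$, with distinct points giving distinct data. Suppose an open subset of $W$ defines an algebraic family. Then for all $t\in\tilde T$ the set $y(t,W)$, where defined, lies in a variety of dimension $m$ whose degree is bounded independently of $t$.*

*Proof.* Let $H_t(e)$ be the dimension of the space of functions of $w$ given by polynomials of degree at most $e$ in $y(t,w)$. For each $t\in U$ there is an integer $c$ with $H_t(e)\le c(e+1)^m$ for all $e$.

These inequalities say that certain determinants $\det\big(M_i(y(t,w_j))\big)$ vanish, where the $M_i$ are monomials. By Baire's theorem, one value of $c$ works on an open set of times. Each determinant is holomorphic on the complement of an analytic subset of some $\tilde T\times W^s$. This complement is connected, so the determinant vanishes identically.

Thus the inequalities hold for all $t$. When $y(t,W)$ is nonempty, its Zariski closure is irreducible, of dimension $m$ and degree at most $m!\,c$. ∎

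## 3. The Fuchsian case

Assume all poles are regular. The nondegenerate representations form a complex symplectic manifold $\mathcal X$ of dimension $2N$ [GHJW].

Let $\gamma$ be a simple closed curve whose monodromy has eigenvalues $\lambda^{\pm1}\ne\pm1$. Conjugate the representation on one side of $\gamma$ by the element with the same eigenlines and eigenvalue ratio $s$. This defines a $\mathbb C^*$-action $\tau_s$, and the Dehn twist acts as $\tau_{\lambda^2}$. The generator of the action is a nonzero multiple of the Hamiltonian field $X_\gamma$ of $\operatorname{tr}\gamma$ [G].

Take an algebraic family of dimension $m>0$ containing a nondegenerate solution. Fix $t_0\in U$, and let $V\subset P_{t_0}$ be the Zariski closure of the family at that time. Replace $W$ by the connected manifold of all nondegenerate smooth points of $V$. By (R1), monodromy identifies $W$ with a submanifold of $\mathcal X$.

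Let $\mathcal N$ be the set of simple closed curves whose trace is nonconstant on $W$.

**Lemma 6.** *If $\gamma\in\mathcal N$, then $X_\gamma$ is tangent to $W$.*

*Proof.* Bounded holomorphic functions on the smooth locus of $V$ are constant. Since $\mathbb C\setminus[-2,2]$ is conformally a punctured disc, $\operatorname{tr}\gamma$ takes a value in $[-2,2]$. Being an open map, it takes values in $(-2,2)$ along a real hypersurface.

If the lemma fails, we can therefore choose $w_0\in W$ with $|\lambda(w_0)|=1$, $\lambda(w_0)\neq\pm1$, $d\lambda\ne0$, and $X_\gamma$ not tangent to $W$. The map $(w,s)\mapsto y(t_0,\tau_sw)$ is then an immersion near $(w_0,1)$. Choose $m+1$ of its components that are local coordinates on $W\times\mathbb C^*$.

Dehn twists are realized by deck transformations of $\tilde T$. By Lemma 5, for each $n$ a nonzero polynomial of bounded degree in these coordinates vanishes on $\{s=\lambda(w)^{2n}\}$. Normalize these polynomials and pass to a nonzero limit.

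The $2n$-th roots of any $s$ accumulate on the whole unit circle. Hence the limit polynomial vanishes on the real hypersurface $\{|\lambda(w)|=1\}$ of $W\times\mathbb C^*$, near $(w_0,1)$. This is impossible. ∎

**Lemma 7.** *At some $\rho\in W$, the differentials $d\operatorname{tr}\delta$, for $\delta\in\mathcal N$, span $T_\rho^*\mathcal X$.*

*Proof.* All traces are algebraic over the traces of the standard generators and of their products in pairs. So some $\gamma\in\mathcal N$ encloses exactly two punctures.

Choose $\rho$ at which $\operatorname{tr}\gamma$ is transcendental over the countable field generated by the constant traces of simple closed curves. Choose standard generators with images $A_1,A_2,B_1,\dots,B_s$, with product $1$, such that $\rho(\gamma)=A_1A_2=C=\operatorname{diag}(\lambda,\lambda^{-1})$.

The groups $\langle A_1,A_2\rangle$ and $\langle B_j\rangle$ are irreducible, since otherwise $\lambda$ would be a product of peripheral eigenvalues. In particular, the off-diagonal entries of $A_1$ and $A_2$ are nonzero. The choice of $\rho$ also gives:

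> $(*)$ If $\operatorname{tr}M$ and one of $\operatorname{tr}C^{\pm1}M$ are among the constant traces, and the diagonal entries of $M$ are equal, then these entries are zero.

Define $B_j$ for all $j\in\mathbb Z$ by $B_{j+s}=CB_jC^{-1}$. Any $s$ consecutive terms form, with $A_1,A_2$, a standard generating system. Call $B_i$ and $B_iB_j$, for $i<j<i+s$, *test words*. For a test word $B$, each $A_lC^nBC^{-n}$ represents a simple closed curve. If $B$ is not diagonal, the trace of this curve varies along the twist flow of $\gamma$. By Lemma 6 the curve lies in $\mathcal N$.

Take a tangent vector killed by all $d\operatorname{tr}\delta$ with $\delta\in\mathcal N$, and denote derivatives along it by dots. An irreducible pair is determined by its three traces, so we may assume $\dot A_1=\dot A_2=0$. For a nondiagonal test word, $\operatorname{tr}(A_lC^n\dot BC^{-n})=0$ for all $n$. Therefore
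$$\dot B\text{ is diagonal},\qquad\operatorname{tr}(A_1\dot B)=\operatorname{tr}(A_2\dot B)=0. \tag{3}$$

We show that all $\dot B_j$ vanish. The trace and determinant of $B_j$ are fixed. So if $B_j$ is nondiagonal, then $\dot B_j=\varepsilon_jH$ with $H=\operatorname{diag}(1,-1)$. If $B_j$ is diagonal, it is noncentral, and $\dot B_j$ has zero diagonal. Call a matrix *monomial* if it is diagonal or antidiagonal.

*Case 1: some $B_i$ is not monomial.* If $CB_i$ represents a curve in $\mathcal N$, then $\operatorname{tr}(C\dot B_i)=0$, so $\varepsilon_i=0$. Otherwise $(*)$ shows that the diagonal entries of $B_i$ differ, and constancy of $\det B_i$ gives $\varepsilon_i=0$. Thus all non-monomial generators are stationary.

Let $B_j$ be monomial, with $i<j<i+s$. The test words $B_iB_j$ and $B_jB_{i+s}$ are nondiagonal, so $B_i\dot B_j$ and $\dot B_jB_{i+s}$ are diagonal. If $B_j$ is antidiagonal, this gives $\varepsilon_j=0$. If $B_j$ is diagonal, it says that each entry of $\dot B_j$ times each diagonal entry of $B_i$ is zero. Again $\dot B_j=0$.

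*Case 2: all $B_j$ are monomial.* Some $B_i$ is antidiagonal. The matrix $A_1$ is not antidiagonal, because $\rho$ is not dihedral. By $(*)$ its diagonal entries $a,a'$ differ. So (3) gives $\varepsilon_i=0$ for every antidiagonal $B_i$.

Fix such an $i$, and let $B_j$ be diagonal with $i<j<i+s$. Write $B_i\dot B_j=\operatorname{diag}(\xi,\xi')$. Then $\dot B_jB_{i+s}=\operatorname{diag}(\lambda^{-2}\xi',\lambda^2\xi)$. The diagonal of $A_2$ is $(\lambda a',\lambda^{-1}a)$, so (3) gives
$$a\xi+a'\xi'=0,\qquad\lambda a'\xi+\lambda^{-1}a\xi'=0,\qquad\lambda^2a'\xi+\lambda^{-2}a\xi'=0.$$
The last two equations give $a'\xi=a\xi'=0$. Since $(a,a')\ne(0,0)$, the first then gives $\xi=\xi'=0$. ∎

By Lemmas 6 and 7, vector fields tangent to $W$ span $T_\rho\mathcal X$. Hence $m=2N$. This proves Theorem 2(a) in the Fuchsian case.

*Proof of Corollary 4.* If the orbit is infinite, let $V$ be a component of its Zariski closure through $\rho$. The mapping class group translates of $V$ are finite in number, so they have bounded degree. Lemmas 6 and 7 apply, with affine coordinates on the character variety in place of $y(t_0,\cdot)$. So $V$ has full dimension. The relative character variety is irreducible [W]. ∎

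## 4. A lemma on hyperelliptic Jacobians

For a curve $\Sigma$ of genus $g\ge1$, let $J^\natural(\Sigma)$ be the algebraic group of line bundles with holomorphic connection [MM]. It is an extension of the Jacobian by $H^0(\Sigma,K_\Sigma)$. Monodromy identifies it analytically with
$$H^1(\Sigma,\mathbb C)/H^1(\Sigma,2\pi i\mathbb Z)\cong(\mathbb C^*)^{2g}.$$
A differential with simple poles and integer residues defines a point of $J^\natural(\Sigma)$, algebraically in families. Its monodromy is the exponential of its periods.

Let $\mathcal H_g$ be the moduli space of hyperelliptic curves of genus $g$ (elliptic curves if $g=1$). A subset is *thin* if it lies in a countable union of locally closed analytic subsets of positive codimension.

Let $Y\subset\mathbb C^{2g}$ be a connected submanifold of dimension $m$ through $0$. Say that $\Sigma$ *algebraizes* $Y$ if, for some isomorphism $\mathbb C^{2g}\cong H^1(\Sigma,\mathbb C)$ defined over $\mathbb Q$, the image of $Y$ in $J^\natural(\Sigma)$ has Zariski closure of dimension $m$.

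**Lemma 8.** *If $0<m<2g$, the curves in $\mathcal H_g$ that algebraize $Y$ form a thin set.*

*Proof.* We use a Gauss map argument, as in [PZ].

The monodromy of the hyperelliptic family has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$ [A]. Hence the curves with nonsimple Jacobian form a thin set, which we discard. For fixed $v\ne0$, the curves having a holomorphic form with period vector $v$ in some rational basis also form a thin set. Otherwise the flat classes that are holomorphic on every curve would form a proper nonzero invariant subspace.

When the Jacobian is simple, every proper connected algebraic subgroup of $J^\natural$ lies in $H^0(K_\Sigma)$. For if it surjected onto the Jacobian, the quotient would be a nonzero vector group, whereas $(\mathbb C^*)^{2g}$ has no nonzero holomorphic homomorphism to $\mathbb C$.

There are countably many possible lattices $L\subset(2\pi i\mathbb Q)^{2g}$, so fix one. The groups $J^\natural(\Sigma)$ in question are then algebraic structures on one Lie group $G=\mathbb C^{2g}/L$. The Zariski closure $\bar Y$ is an irreducible analytic set of dimension $m$ containing the image of $Y$, so it does not depend on $\Sigma$.

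Let $G_1$ be the identity component of the stabilizer of $\bar Y$, and let $G_2$ be the subgroup generated by $\bar Y$. Both are connected and algebraic for each structure, with $G_1\ne G$ and $G_2\ne0$. If either is proper and nonzero, a fixed vector is holomorphic on all our curves, and they form a thin set. So assume $G_1=0$ and $G_2=G$.

Write $Y$ locally as a graph over $m$ of the linear coordinates. Let $F$ be the field generated over $\mathbb C$ by all derivatives of positive order of the graphing functions. Invariant one-forms are algebraic, so $F\subset\mathbb C(\bar Y)$ for each structure.

If $\operatorname{trdeg}F<m$, all these derivatives are constant along some curve in $Y$. The germs of $Y$ along this curve are translates of each other, contradicting $G_1=0$. Hence, for any two structures, both function fields of $\bar Y$ are algebraic over $F$.

The diagonal copy of $\bar Y$ in $J^\natural(\Sigma)\times J^\natural(\Sigma')$ is therefore algebraic. So is the subgroup it generates, which is the diagonal. Thus $\Sigma$ and $\Sigma'$ have isomorphic Jacobians. By Torelli's theorem this leaves countably many curves. ∎

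## 5. Stable triangulations

In §§5–6 there is at least one irregular pole. Let $r$ be the number of even circles.

A *triangulation* cuts $S$, along disjoint arcs between marked points, into triangles and once-punctured monogons. By Euler's formula it has $2N+r$ arcs. Its *edges* are its arcs and the segments.

An arc is *good* for a Stokes datum if $\lambda_e\ne0$, and a set of arcs is good if each arc is. On a triangle with good edges, the vectors $u_v$ are determined up to $\mathrm{SL}_2$ by the three $\lambda_e$. On a monogon, the vector and the monodromy are determined by $\lambda_e$ and the trace. Gluing along a good arc is unique. So **the $\lambda_e$ on the edges of a good triangulation determine the datum.**

A real function $c$ on the marked points is *alternating* if $c(v)+c(v')=0$ for each segment $vv'$. It then vanishes on odd circles. A triangulation is *stable* if the only alternating function with
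$$c(v)+c(v')\ge0\quad\text{for all arcs }vv' \tag{4}$$
is zero.

**Proposition 9.** *All but countably many nondegenerate Stokes data admit a good stable triangulation.*

Call a datum *two-valued* if the lines at the marked points of the universal cover take only two values. A nondegenerate datum is not two-valued. If cutting along good arcs leaves only two-valued pieces, then the whole datum is two-valued, because adjacent pieces share two distinct lines.

### 5.1 Ears

Choose one circle as the *root*. Call the punctures and the other circles *objects*. Transport a line to an object along a path. A puncture *preserves* the line if its monodromy fixes it. A circle *preserves* the line if every second line along its universal cover equals it. An object preserves at most two lines.

An *ear* at a marked point $v$ of the root is one of the following:

* **(P)** a punctured monogon based at $v$;
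* **(B)** a triangle with apex $v$ whose base is a segment of another circle;
* **(S)** a triangle bounded by two consecutive segments of the root and an arc ending at $v$.

An ear is good if its arcs are. If an object does not preserve $\ell_v$ along some simple path from $v$, there is a good ear of type (P) or (B) along that path, possibly winding around the object.

Removing an ear leaves a connected surface with a new root. A (B) ear merges the other circle into the root. Condition (4) on the arcs of an ear of $S$ at $v$ gives $c(v)\ge0$. For a (B) ear it gives $|c|\le c(v)$ on the other circle.

Call a marked point *sharp* if its two neighbours on the circle carry distinct lines.

**Lemma 10.** *Suppose the root has at least two marked points, no puncture has monodromy $\pm1$, and the datum is not two-valued. Then a good triangulation can be obtained by successively removing one ear of type (P) or (B) for each object, and triangulating the remaining polygon. An alternating function satisfying (4) and vanishing on the root then vanishes everywhere.*

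*Proof.* We claim that, while an object remains, we can remove a good ear so that the new root has a sharp point.

Suppose the root has a sharp point $v_2$. Let $v_1,v_3$ be its neighbours, and let $\ell_1,\ell_2,\ell_3$ be the three distinct lines. Take a path from $v_2$ to an object, and slide its origin to $v_1$ or $v_3$. A good ear at $v_1$ or $v_3$ leaves $v_2$ sharp. If there is none, the object preserves $\ell_1$ and $\ell_3$, and we use an ear at $v_2$:

* For a puncture with monodromy $M$, suitably oriented, the new root contains the consecutive lines $\ell_1,\ell_2,M\ell_2$. These are distinct.
* For a circle, whose lines alternate between $\ell_1$ and $\ell_3$, choose the base so that the new root contains $\ell_1,\ell_2,\ell_3$ consecutively.

Suppose the root has no sharp point, so that its lines alternate between $a$ and $b$. Take disjoint paths from a segment to all the objects. Since the datum is not two-valued, one of two things happens, after exchanging $a$ and $b$ if needed.

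* A puncture has $Ma\notin\{a,b\}$. Its ear gives consecutive lines $b,a,Ma$.
* A circle has a line $\ell\notin\{a,b\}$. Take as base a segment with $\ell$ at the appropriate end, and an apex whose line $a$ differs from the line at the other end. This gives consecutive lines $b,a,\ell$.

This proves the claim. We end with a polygon carrying at least three distinct lines. If some line occurs only once, draw all diagonals from its vertex. Otherwise cut off a sharp vertex, which does not change the set of lines, and repeat.

The last assertion follows by applying the inequality for (B) ears successively. ∎

If an odd circle has at least three marked points, take it as the root. Lemma 10 then gives a good stable triangulation.

If two circles have one marked point each, join them by a good arc. This is possible because one of two consecutive lines differs from any given line. Cut along the arc and apply Lemma 10.

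It remains to treat the cases where all circles are even, or the only odd circle has one marked point.

### 5.2 Seeds

If there is an odd circle, take it as the root. A *seed* is then one good ear of type (P) or (B).

If all circles are even, a *seed* is a pair of disjoint good ears at marked points of opposite parity on one root, not going to the same object.

In both cases, condition (4) on the arcs of a seed forces $c=0$ on the root and on the circles merged with it.

**Lemma 11.** *All but countably many nondegenerate data that have a seed admit a good stable triangulation.*

*Proof.* Let $S'$ be the complement of the seed. It is connected, and its root has an even number of marked points. If the datum on $S'$ is not two-valued, apply Lemma 10. Otherwise some ear $E$ of the seed is not two-valued.

Suppose a puncture of $S'$ exchanges the two lines. Replace $E$ by a (P) ear around this puncture, drawn in $S'$ at the same marked point. This ear is good. The new complement contains $E$, so Lemma 10 applies.

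Otherwise the local system on $S'$ is diagonal. The exponents determine it, and the lines on its other circles, up to finitely many choices. The $\lambda_e$ along the root of $S'$ then determine the vectors $u_v$ there, up to automorphism. Their alternating product is, up to sign, an eigenvalue of the monodromy around that root. So it takes finitely many values.

Rescale the $u_v$ so that the $\lambda_e$ on the segments of $S$ take fixed values. Let $n$ be the number of arcs in the seed. Up to finitely many choices, the datum is determined by the $\lambda_e$ on these arcs, a point of $(\mathbb C^*)^n$. Each arc occurs once in the alternating product, so this point lies on one of finitely many hypersurfaces.

The remaining rescalings give one factor $\mathbb C^*$ for each even circle among the root and the circles merged with it. There are exactly $n-1$ such circles. This torus preserves the hypersurfaces. It has finite stabilizers, because the seed forces $c=0$ on these circles. It therefore has finitely many orbits on the hypersurfaces.

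Each seed thus gives finitely many exceptional data, and there are countably many possible seeds. ∎

### 5.3 Finding a seed

Suppose the only odd circle has one marked point. If all objects preserved its line, the monodromy around the root would fix that line. This is impossible, since the two ends of the segment carry distinct lines. So there is a seed.

From now on all circles are even, and we assume there is no seed.

**Step 1: every circle has two marked points or no sharp point.** Suppose a circle with $k\ge4$ has a sharp point $v_0$. Take it as the root, and number its lines $\ell_j$, $j\in\mathbb Z$. Cut off $v_0$ by an (S) ear.

There is no good ear at an even point of the remainder. Hence $\ell_2=\ell_4=\dots=\ell_{k-2}$, and this line $b$ is preserved by all objects. It is therefore monodromy invariant. Irreducibility gives $\ell_0\ne b$, so $v_1$ and $v_{-1}$ are sharp.

Apply the same argument to these two points. We find that $\ell_{-1}$ and $\ell_1$ are also invariant and preserved by all objects. If $k\ge6$, we also find that both equal $\ell_3$, which contradicts the sharpness of $v_0$. So $k=4$. The three lines $\ell_{-1},\ell_1,b$ are distinct, so there are no objects. Then $N=0$, a contradiction.

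**Step 2.** Take any root, any segment with lines $a,b$, and any disjoint paths from that segment to the objects. We claim that *one object preserves neither $a$ nor $b$, and all the others preserve both.*

By Step 1, a line on the root that is fixed by the monodromy around the root is preserved by the root. By irreducibility, some object $O$ fails to preserve $a$, and some object $O'$ fails to preserve $b$. If the claim is false, we can take $O\ne O'$.

If the path to $O$ leaves the segment on the $a$-side of the path to $O'$, we get a seed. Suppose the order is reversed. If $O'$ preserves $a$, reroute the path to $O$ around $O'$. This corrects the order without changing the transport of $a$. Argue symmetrically if $O$ preserves $b$. If neither holds, exchange the roles of $O$ and $O'$. Each case gives a seed, which proves the claim.

Note that if a circle has two marked points and monodromy $M$, the exponents fix
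$$\det(u_1,Mu_0)/\det(u_0,u_1). \tag{5}$$
Up to sign, this is a diagonal entry of $M$ in the basis $(u_0,u_1)$.

**Step 3: the exceptional object $O$ is a puncture.** The monodromy around the root is then not diagonal in the basis $(a,b)$, so the root has two marked points. The other objects are diagonal, with finitely many possibilities. By (5) and the trace condition, the diagonal entries of the monodromy at $O$ have finitely many possibilities. Its off-diagonal entries are nonzero and have known product. Up to diagonal conjugation, this leaves finitely many data.

**Step 4: $O$ is a circle.** Suppose there is another object $O'$. Take $O$ as a new root, with any segment of its universal cover. Run paths from this segment back along the path to $O$, and on to the old root and the other objects. By Step 2, the old root or $O'$ preserves both lines of the segment. In either case these lines are $a$ and $b$. So $O$ preserves $a$, a contradiction.

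Thus $S$ is an annulus without punctures. Let $M$ be its monodromy, and let $\ell_i,\ell'_j$ be the lines on the two sides of its universal cover. There is a triangulation by arcs joining the two circles that contains the arcs $(i,j)=(0,0),(1,0),(1,1),(2,1)$. It is stable, and it is good if $\ell_i\ne\ell'_j$ for all $i,j$.

A common line $\ell_i=\ell'_j$ cannot be fixed by $M$, by irreducibility and Step 1. If $M$ has infinite order in $\mathrm{PGL}_2$, each equation $\ell_i=M^n\ell'_j$ therefore holds for at most one $n$. A high power of the Dehn twist then makes the triangulation good.

Finally, suppose $M$ has finite order and, after renumbering, $\ell_0=\ell'_0$. This line is not fixed by $M$, so both circles have two marked points. The pair $(M,\ell_0)$ is determined by $\operatorname{tr}M$, and (5) determines $\ell_1$ and $\ell_1'$. This leaves countably many data.

Proposition 9 is proved. ∎

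## 6. The irregular case

Suppose an algebraic family containing a nondegenerate solution has dimension $m$, with $0<m<2N$. Shrink $W$ so that all its members are nondegenerate. By (R1) and Proposition 9, we can shrink it further so that one stable triangulation $\Delta$ is good for all of them.

### 6.1 Coordinates on Stokes data

Let $\Lambda$ be the lattice of integer vectors $n=(n_e)$, indexed by the edges of $\Delta$, whose sum over the edge ends at each marked point is zero. The monomials $\lambda^n$ with $n\in\Lambda$ are those invariant under rescaling the $u_v$. Stability makes the defining equations independent, so $\Lambda$ has rank $2N+r$.

The vectors supported on segments form a saturated sublattice $\Lambda_0$ of rank $r$. Their monomials are fixed by the exponents. Choose $n^1,\dots,n^{2N}$ giving a basis of $\Lambda/\Lambda_0$, and put $X_i=\lambda^{n^i}$. Then $X=(X_i)$ determines any datum for which $\Delta$ is good.

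After shrinking $W$ around a general point $w_0$, the set
$$Y=\log X(W)-\log X(w_0)$$
is a connected $m$-dimensional submanifold of $\mathbb C^{2N}$. We will show that a non-thin set of curves algebraizes $Y$.

### 6.2 Boutroux curves

Consider positive weights $\mu_e$ on the arcs such that
$$\sum_{e=vv'}\mu_e\big(c(v)+c(v')\big)=0\quad\text{for every alternating }c. \tag{6}$$
By stability and Stiemke's theorem of the alternative, they form a nonempty open cone in a rational subspace of dimension $2N$.

Take the graph dual to $\Delta$, with a vertex in each triangle and at each puncture. Give length $\mu_e$ to the edge crossing an arc $e$, and infinite length to edges crossing segments. The faces correspond to the marked points. Glue a half-plane $\{\operatorname{Re}\zeta\ge0\}$ into each face, as in [Gu].

The differentials $d\zeta^2$ define a meromorphic quadratic differential $Q_0\,dx^2$ on $\mathbb P^1$. It has simple zeros at the trivalent vertices, simple poles at the punctures, and a pole of order $k_i+2$ for each circle. Each edge of $\Delta$ is represented by a line $\operatorname{Im}\zeta=\text{const}$ running from pole to pole. Choose $x$ so that $\infty$ avoids these lines, the zeros and the poles.

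At an even pole, the residue of $\sqrt{Q_0}\,dx$ is proportional to the alternating sum of the finite boundary lengths of the half-planes. It vanishes by (6).

The polar parts $\varphi_i$ of $\int\sqrt{Q_0}\,dx$ define a time, with $Q_0=\varphi_i'^2+O(z^{-d_i})$. At even poles we choose their signs to match the marked points. Braiding the poles and rotating the leading coefficients realizes every mapping class that preserves the poles and these signs. So our identification with $S$ comes from a point $t\in\tilde T$.

The double cover $\Sigma_\mu$ on which $\sqrt{Q_0}$ is defined has $2N+2$ branch points, hence genus $N$. The periods of $\sqrt{Q_0}\,dx$ are purely imaginary, and the numbers $2i\mu_e$ are among them. So for almost every $\mu$, the periods over a basis of $H_1(\Sigma_\mu,\mathbb Q)$ are linearly independent over $\mathbb Q$.

**Lemma 12.** *Given a thin subset of $\mathcal H_N$, the curve $\Sigma_\mu$ lies outside it for almost every $\mu$.*

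*Proof.* Consider all quadratic differentials with these orders of zeros and poles and with zero residues. For a fixed time they form an open subset of an affine space $\{Q_0+h/D\}$. Modulo Möbius transformations they therefore form an irreducible variety $\mathcal Q$ of dimension $2N$.

We claim that $\mathcal Q\to\mathcal H_N$ is dominant. A first order variation fixing the branch points has the form
$$\delta\sqrt{Q_0}=\Big(c_0+\sum_j\frac{c_j}{x-a_j}\Big)\sqrt{Q_0},$$
where $j$ runs over the even poles. The residues stay zero only if $\sum_jG_{ij}c_j=0$, where $G_{ij}=\operatorname{Res}_{a_i}\sqrt{Q_0}\,dx/(x-a_j)$.

Replacing $Q_0$ by $Q_0+s/D$ leaves the off-diagonal entries of $G$ unchanged, and adds a nonzero multiple of $s$ to each diagonal entry. So $\det G\ne0$ in general, and the general fibre has dimension one. As $\dim\mathcal H_N=2N-1$, the claim follows.

The preimage of a thin set is therefore covered by countably many manifolds of dimension less than $2N$. Choose $2N$ weights that are coordinates on the cone (6). Up to the factor $2i$ they are periods, hence values of countably many local holomorphic maps $\mathcal Q\to\mathbb C^{2N}$. The exceptional weights thus lie in countably many complex submanifolds of $\mathbb C^{2N}$ of positive codimension. These meet $\mathbb R^{2N}$ in a null set. ∎

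### 6.3 Asymptotics

Fix $\mu$ with independent periods, and write $\Sigma=\Sigma_\mu$. Let $t_R$ be the time obtained by multiplying every $\varphi_i$ by $R>0$. In (2) we may take $Q_{t_R}=R^2Q_0+RQ_*+Q_{**}$, where $Q_*$ and $Q_{**}$ account for the second and third terms of (1). Write $Rh$ in place of $h$.

Choose distinct points $q_j$ away from the edges of $\Delta$ and from the zeros and poles of $Q_0$. Choose roots $\pi_j=\sqrt{Q_0(q_j)}$. Let $\xi=(q,h)$ range over a small ball.

For bounded $p/R$, apparentness reads $(p_j/R)^2=Q_0(q_j)+O(1/R)$. The implicit function theorem gives a solution $p_j=R\pi_j+O(1)$, holomorphic in $\xi$. We obtain an equation in $P_{t_R}$ with
$$Q=R^2Q_0+RQ_1+Q_2,\qquad Q_1=Q_*+\frac hD-\sum_j\frac{\pi_jD(q_j)}{D(x)(x-q_j)},$$
where $Q_2$ has bounded coefficients. Put
$$\eta_\xi=\frac{Q_1\,dx}{2\sqrt{Q_0}},\qquad f\,dx=R\sqrt{Q_0}\,dx+\eta_\xi.$$

We use the Liouville–Green theorem [O, Ch. 6, §11]. Along a path on which $\operatorname{Re}\int f\,dx$ is monotone, there are solutions $f^{-1/2}e^{\pm\int f}(1+\varepsilon)$, with $\varepsilon\to0$ at the end where the exponential decays. Both $|\varepsilon|$ and $|\varepsilon'/f|$ are at most $e^{\mathcal V}-1$, where
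$$\mathcal V=\int\Big|f^{-1/2}(f^{-1/2})''-\frac{Q-f^2}{f}\Big|\,|dx|.$$

Along an edge of $\Delta$ the ratio $Q_1/Q_0$ is bounded. So $f=R\sqrt{Q_0}\,(1+O(1/R))$, and monotonicity holds for large $R$.

Near an irregular pole, $Q-f^2=Q_2-Q_1^2/(4Q_0)=O(z^{-d_i})$. The integrand of $\mathcal V$ is therefore
$$R^{-1}O\big(|z|^{\kappa_i-1}+|z|^{\kappa_i+1-d_i}\big)=R^{-1}O(|z|^{-1/2}).$$
Hence $\mathcal V=O(1/R)$, uniformly in $\xi$.

In the half-plane of $v$, take the branch $f_v$ of $f$ with $\sqrt{Q_0}\,dx=d\zeta$, and a base point $x_v$ near the pole. Normalize the recessive solution by $u_v\sim f_v^{-1/2}\exp(-\int_{x_v}^xf_v\,dx)$.

For an edge $e=vv'$, let $\tilde e$ be the path from $x_v$ to $x_{v'}$ along $e$, lifted to $\Sigma$ starting on the sheet of $f_v$. It ends on the sheet of $-f_{v'}$. Computing the Wronskian at a point of $e$ gives
$$\lambda_e=2\epsilon_e\exp\Big(-\int_{\tilde e}f\,dx\Big)\big(1+O(1/R)\big),\qquad\epsilon_e^4=1.$$

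Let $\iota$ be the involution of $\Sigma$. For $n\in\Lambda$, the chain $\gamma_n=\sum n_e(\tilde e-\iota\tilde e)$ is a cycle. Its intersection number with the cycle lying over the graph edge dual to an arc $e$ is $\pm2n_e$. So it is null-homologous only if $n\in\Lambda_0$. The cycles $\gamma_i=\gamma_{n^i}$ therefore form a basis of $H_1(\Sigma,\mathbb Q)$.

We conclude that $\Delta$ is good for our equation when $R$ is large, and that
$$X_i(\xi,R)=\epsilon_i\exp\Big(-\frac R2\oint_{\gamma_i}\sqrt{Q_0}\,dx-\frac12\oint_{\gamma_i}\eta_\xi\Big)\big(1+O(1/R)\big), \tag{7}$$
with constant fourth roots of unity $\epsilon_i$.

### 6.4 The limit

The map $\xi\mapsto(\oint_{\gamma_i}\eta_\xi)_i$ is a local biholomorphism. Indeed, the derivatives in $h$ give all holomorphic forms on $\Sigma$. The derivative in $q_j$ has double poles without residue over $q_j$. Its cup product with the holomorphic form $x^l\,dx/(D\sqrt{Q_0})$ is $q_j^l$ times a nonzero number independent of $l$. The resulting Vandermonde matrix is invertible.

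The real parts of the periods of a holomorphic form can be prescribed freely. So we can choose $h$ at the centre $\xi_0$ of the ball so that the main term of (7) has modulus $|X_i(w_0)|$ there. By Kronecker's theorem, there is a sequence $R\to\infty$ along which the phases converge to those of $X(w_0)$. Along it,
$$X_i(\xi,R)\longrightarrow X_i(w_0)\exp\Big(-\frac12\oint_{\gamma_i}(\eta_\xi-\eta_{\xi_0})\Big) \tag{8}$$
uniformly.

The limit is invertible near $\xi_0$. For $w$ near $w_0$, we can therefore solve $X(\xi_R(w),R)=X(w)$, and $\xi_R$ converges to an embedding $\xi_\infty$. By §6.1 and (R1), the equation with parameters $\xi_R(w)$ is $y(t_R,w)$.

Now apply Lemma 5. The function $h$ is rational of bounded degree in $(q,p)$. So any $m+1$ coordinates of $\xi_R(w)$ satisfy a nonzero polynomial relation of degree bounded independently of $R$. Normalize these relations and pass to the limit. We find that the image of $\xi_\infty$ has Zariski closure of dimension $m$.

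The form $2(\eta_\xi-\eta_{\xi_0})$ is holomorphic on $\Sigma$, except for simple poles with integer residues over the apparent singularities. It defines a point of $J^\natural(\Sigma)$ depending algebraically on $(q,\pi,h)$. By (8), its periods at $\xi_\infty(w)$ are $-4(\log X(w)-\log X(w_0))$. Hence $\Sigma$ algebraizes $Y$.

This holds for almost every $\mu$, which contradicts Lemmas 8 and 12. Theorem 2(a) is proved. ∎

## 7. End of the proofs

*Proof of Theorem 2(b).* Let $u_\pm$ be solutions in the two lines, with Wronskian $2$, and put $v=u_+u_-$. Then $v^2$ is a rational function of $x$, of degree bounded in terms of the formal type, and
$$v'^2-2vv''+4Qv^2=4.$$
Conversely, such a function $v$ gives an invariant pair of lines. So the equations with an invariant pair exchanged at given poles form a constructible set defined over $\mathbb C(t)$. An irreducible equation has finitely many invariant pairs. After shrinking $W$, we may thus assume that the exchanged poles are fixed and that $v$ depends algebraically on the equation.

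Let $\Sigma_t$ be the double cover branched at the $2g+2$ exchanged poles. The form $d\log(u_+/u_-)=\pm2\,dx/v$ is meromorphic on $\Sigma_t$. For two nearby members of the family, the difference of these forms has only simple poles, with integer residues. It defines a point of $J^\natural(\Sigma_t)$, algebraically in the equations.

The monodromy of this point is independent of $t$. With one member fixed, it determines the Stokes datum of the other up to finitely many choices. By (R1), $m\le2g$, and we obtain an $m$-dimensional submanifold of $\mathbb C^{2g}$ that every $\Sigma_t$ algebraizes. If $g\geq1$, these curves fill an open subset of $\mathcal H_g$. Lemma 8 gives $m\in\{0,2g\}$. ∎

*Proof of Theorem 1.* Put $m=\operatorname{trdeg}K(y)/K$. The ideal of relations of $y$ over $K$ is stable under the derivations defined by the Garnier system. Choose finitely many generators. Shrink the domain so that their coefficients, and those expressing their derivatives in terms of the generators, are holomorphic.

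The zero sets $V_t$ are then carried to each other by the flows. For general $t_0$, the variety $V_{t_0}$ is smooth of dimension $m$ at $y(t_0)$. The solutions through nearby points of $V_{t_0}$ form an algebraic family of dimension $m$ containing $y$. Part (a) follows from Theorem 2(a).

In case (b), the generic point $y$ lies in the constructible set described above. So do all nearby points of $V_{t_0}$, for general $t_0$. They remain irreducible and non-smaller, and Theorem 2(b) applies. ∎

*Proof of Corollary 3.* Suppose $y$ is not algebraic and lies in a tower. Take the first $i$ such that $y$ is algebraic over $K_i$. By Theorem 1, its transcendence degree over $K_{i-1}$ is $2N$, or $2g\ge2$ in the dihedral case. So the $i$-th step is of the second kind.

Replace $K_{i-1}$ by a finite extension and the group by the Galois group. We may then assume that $z$ is generic over $K_{i-1}$ in a connected group $G$ [Ko, Ch. VI]. Write $y=F(t,z)$, where $F$ is a nonconstant algebraic function of $z$ over $K_{i-1}$.

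For constant $\gamma\in G$, the substitution $z\mapsto z\gamma$ is a differential isomorphism over $K_{i-1}$. So for $\gamma$ near $1$, the function $F(t,z\gamma)$ is a solution of the same type as $y$. Letting $\gamma$ run along a suitable algebraic curve gives an algebraic family of dimension one. This contradicts Theorem 2. ∎
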